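\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\MST}{MST}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}

\begin{document}
\title{The Weighted Girth Conjecture is False,\\ and the Optimal Lightness of 3-Spanners is $\Theta(n^{3/4})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of edges needed by a spanner of a general graph is governed by unweighted graphs of high girth. The weighted girth conjecture of Elkin, Neiman and Solomon predicts the same for the weight of a spanner: among graphs of weighted girth $g$, where $g \ge 3$ is an integer, an unweighted one has the largest lightness. We disprove this conjecture for every odd $g$. For each such $g$, and for infinitely many $n$, weighted graphs beat all unweighted ones by a factor bounded away from $1$. The proof does not assume the Erd\H{o}s girth conjecture.

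We also determine, up to a constant factor, the optimal lightness of $t$-spanners for every real $1 \le t<5$. For stretch $3+\eps$ it is $\Theta(\min\{\sqrt{n}/\eps,\, n^{3/4}\})$. Thus the factor $1/\eps$ in the upper bound of Le and Solomon is necessary at this stretch, and the optimal lightness of $3$-spanners, which was known to lie between $n^{2/3}$ and $n$, is $\Theta(n^{3/4})$. Along the way we show that the greedy $(2k-1)$-spanner has lightness $O(k\, n^{1/k+1/k^2})$, a polynomial improvement for every fixed $k \ge 2$.
\end{abstract}

\section{Introduction}

A \emph{$t$-spanner} of a weighted graph $G$ is a spanning subgraph in which every distance is at most $t$ times the corresponding distance in $G$. The number $t$ is the \emph{stretch} of the spanner, and its \emph{lightness} is its weight divided by the weight of a minimum spanning tree of $G$. The basic question about light spanners is how much lightness a given stretch requires.

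For restricted inputs, constant lightness is often possible with stretch arbitrarily close to $1$. This is so in low-dimensional Euclidean space \cite{DHN93}. Gottlieb and Solomon \cite{GS14} proved it for snowflakes of doubling metrics, and it was later established for all doubling metrics \cite{Got15,FS20,BLW19} and for minor-free graphs \cite{BLW17}.

For general graphs, or equivalently general metrics, less is known. Every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1/k})$ edges per vertex \cite{ADDJS93}. A sequence of papers \cite{CDNS95,ENS15,CW18} led to the theorem of Le and Solomon \cite{LS23} (see also \cite{Bod25}) that stretch $(1+\eps)(2k-1)$ can be achieved with lightness $O(n^{1/k}/\eps)$. This leaves open the correct dependence on $\eps$, and the lightness at stretch exactly $2k-1$. For the latter, with $k \ge 2$ fixed, the best upper bound was $O(n^{1/(k-1)})$, obtained by using the theorem with $k-1$ in place of $k$. At stretch $3$ this is the $O(n)$ bound of \cite{ADDJS93}. Bodwin and Flics \cite{BF25} proved a lower bound of $\Omega(\eps^{-1/k} n^{1/k})$ for $\eps = \Theta(n^{-1/(2k-1)})$, assuming the Erd\H{o}s girth conjecture with parameter $k-1$. At stretch $3$ their bound is $\Omega(n^{2/3})$ and is unconditional.

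Elkin, Neiman and Solomon \cite{ENS15} recast these questions as an extremal problem. The \emph{weighted girth} of a graph is the minimum, over its cycles, of the weight of the cycle divided by the weight of its heaviest edge. Their \emph{weighted girth conjecture} states that for every integer $g \ge 3$, the largest lightness of an $n$-vertex graph of weighted girth $g$ is attained by an unweighted graph. The lower bound of \cite{BF25} refutes the variants in which $g$ is not an integer, or in which the weighted girth is required to exceed $g$ strictly. It does not refute the conjecture itself, which Bodwin and Flics describe as the main open problem in the area.

In this paper we disprove the conjecture, and we answer the two preceding questions for all stretch values below $5$.

Our first result, presented in Section \ref{sec:upper}, is an upper bound that needs no slack in the stretch. Theorem \ref{thm:upper} shows that the greedy $(2k-1)$-spanner has lightness $O(k\, n^{1/k+1/k^2})$. This improves $O(n)$ to $O(n^{3/4})$ at stretch $3$, and $O(n^{1/2})$ to $O(n^{4/9})$ at stretch $5$.

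In Section \ref{sec:lower} we turn to lower bounds. By Theorem \ref{thm:tight}, for all $0 \le \eps < 2$ the optimal lightness at stretch $3+\eps$ is
$$\Theta\left(\min\left\{\frac{\sqrt{n}}{\eps},\; n^{3/4}\right\}\right).$$
So for $k=2$ the bound of Le and Solomon is tight until $\eps$ drops to $n^{-1/4}$, and from there on our upper bound is tight. For stretch $5+\eps$, Theorem \ref{thm:five} gives a lower bound of $\Omega(\eps^{-2/3} n^{1/3})$ whenever $\eps \ge n^{-1/13}$, by a construction based on Hermitian curves. For a fixed $\eps$, no dependence on $\eps$ was previously known to be necessary at either stretch.

The conjecture is disproved in Section \ref{sec:conj}. Theorem \ref{thm:conj} shows that weighted graphs beat unweighted ones asymptotically by a factor of at least $2$ for $g=3$, at least $\sqrt{2}$ for $g=5$, and, for infinitely many $n$, at least
$$\left(1+\frac1k\right) 2^{-1/k} > 1$$
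for every $g = 2k+1 \ge 5$. For most $g$, even the exponent of $n$ in the unweighted optimum is unknown. Our proof therefore starts from an arbitrary extremal graph and improves on it.

Three questions remain open: the conjecture for even $g$ and large $n$, whether it holds up to an absolute constant factor, and the tight lightness for stretch $5$ and above.

The rest of this section fixes notation. Sections \ref{sec:upper}, \ref{sec:lower} and \ref{sec:conj} contain the proofs of the results above. Section \ref{sec:apps} gives two consequences, including an unconditional polynomial gap between lightness and sparsity for infinitely many $k$.

\subsection{Preliminaries}

Graphs are simple unless stated otherwise. Weighted graphs are connected, have at least two vertices, and have positive weights $w$. The \emph{lightness} of such a graph $G$ is $w(G)/w(\MST(G))$.

\paragraph{Weighted girth.}
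The weighted girth of $G$ is $\min_C w(C)/\max_{e \in C} w(e)$, where $C$ ranges over the cycles of $G$. It never exceeds the ordinary girth. For $t \ge 1$, let $\Lambda(n,t)$ be the supremum of the lightness over graphs with at most $n$ vertices and weighted girth greater than $t+1$.

The greedy $t$-spanner of a graph contains a minimum spanning tree and has weighted girth greater than $t+1$. Conversely, a graph of weighted girth greater than $t+1$ has no $t$-spanner other than itself \cite{ADDJS93,ENS15}. Hence $\Lambda(n,t)$ is the best lightness that can be guaranteed for $t$-spanners of graphs with at most $n$ vertices, and the greedy spanner achieves it.

\begin{fact}[\cite{LS23,Bod25}]\label{fact:ls}
For every integer $k \ge 1$ and every $0 < \eps \le 1$, we have $\Lambda(n,2k-1+\eps) = O(k\, n^{1/k}/\eps)$.
\end{fact}

This is the theorem of Le and Solomon quoted above, with the slack written additively.

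\paragraph{Unweighted graphs.}
Let $\gamma_k(n)$ be the largest number of edges in an $n$-vertex graph of girth greater than $2k$. We use the Moore bound \cite{AHL02} and the probabilistic lower bound of Erd\H{o}s \cite{Erd59}.

\begin{fact}\label{fact:moore}
We have $\gamma_k(n) \le \frac12 (n^{1+1/k} + n)$. Also, for every $k$ there is $c>0$ such that $\gamma_k(n) \ge n^{1+c}$ for all large $n$.
\end{fact}

\paragraph{Bridges.}
Some of our constructions may be disconnected. To \emph{add bridges} means to join the components, in the pattern of a tree, by new edges of weight $1$. This creates no new cycle.

\section{Upper bound via a Hamiltonian path}\label{sec:upper}

Let $k \ge 2$, and let $G$ be an $n$-vertex graph of weighted girth greater than $2k$. We bound the weight of the short edges of $G$ by counting them. We move the long edges to a graph with far fewer vertices, at the cost of one unit of weighted girth. As in \cite{CDNS95,GS14,ENS15}, the smaller graph is obtained by cutting a light Hamiltonian path into pieces.

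Let $T$ be a minimum spanning tree of $G$, let $M = w(T)$, and let $d_T$ denote distance in $T$. List the vertices in preorder as $v_1,\ldots,v_n$, and set $\pi(v_i) = \sum_{j<i} d_T(v_j,v_{j+1})$. Then $0 \le \pi(v) < 2M$ and $d_T(u,v) \le |\pi(u)-\pi(v)|$ for all $u,v$.

Fix an integer $N \ge 2$ and put $\delta = 2M/N$. The \emph{block} of a vertex $v$ is $\lfloor \pi(v)/\delta \rfloor$. An edge outside $T$ is \emph{long} if its weight is at least $2k\delta$, and \emph{short} otherwise. Define a multigraph $G'$ on $\{0,\ldots,N-1\}$ as follows. Consecutive integers are joined by a \emph{path edge} of weight $\delta$. Each long edge of $G$ is placed, with its original weight, between the blocks of its endpoints.

\begin{lemma}\label{lem:blocks}
The multigraph $G'$ is simple and has weighted girth greater than $2k-1$.
\end{lemma}

\begin{proof}
Let $C$ be a cycle of $G'$, where loops and pairs of parallel edges count as cycles. It contains $h \ge 1$ long edges, and its heaviest edge $e$ is long. Between two consecutive long edges, $C$ follows some number $s \ge 0$ of path edges, from the block of an endpoint $u$ of the first to the block of an endpoint $v$ of the second. Thus $d_T(u,v) \le (s+1)\delta$.

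Replace each of these $h$ stretches by the corresponding path in $T$. Since $w(C) \ge 2k\delta h$, we obtain a closed walk in $G$ of weight at most
$$w(C) + h\delta \le \left(1+\frac{1}{2k}\right) w(C).$$
The walk traverses $e$ exactly once, so it contains a cycle through $e$. That cycle has weight greater than $2k\, w(e)$. Therefore $w(C) > \frac{4k^2}{2k+1}\, w(e) > (2k-1)\, w(e)$. In particular $C$ has more than $2k-1 \ge 3$ edges, so $G'$ is simple.
\end{proof}

\begin{theorem}\label{thm:upper}
For every integer $k \ge 1$, the greedy $(2k-1)$-spanner of an $n$-vertex graph has lightness $O(k\, n^{1/k+1/k^2})$. More generally, for $0 \le \eps < 2$ (with $1/0 = \infty$),
$$\Lambda(n,2k-1+\eps) = O\left(k\, n^{1/k} \cdot \min\{1/\eps,\; n^{1/k^2}\}\right).$$
\end{theorem}

\begin{proof}
By Fact \ref{fact:ls}, and since $\Lambda$ is non-increasing in the stretch, it suffices to treat $\eps=0$. If $k=1$, then every edge $(u,v)$ has weight at most $d_T(u,v) \le M$, and the lightness is at most $n^2$.

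Let $k \ge 2$. The path edges form a spanning tree of $G'$ of weight less than $2M$. Apply Lemma \ref{lem:blocks}, and then Fact \ref{fact:ls} with parameters $k-1$ and $1$. The long edges have total weight at most
$$2M \cdot \Lambda(N,2k-2) = O(k\, N^{1/(k-1)}) \cdot M.$$
Since $G$ has girth greater than $2k$, it has at most $n^{1+1/k}$ short edges, each of weight less than $4kM/N$. Hence
$$\frac{w(G)}{M} \le 1 + O(k\, N^{1/(k-1)}) + \frac{4k\, n^{1+1/k}}{N}.$$
Taking $N = \lceil n^{1-1/k^2} \rceil$ completes the proof.
\end{proof}

\section{Lower bounds via clustered graphs}\label{sec:lower}

The proof of Theorem \ref{thm:upper} indicates what a tight example looks like. It is a dense graph of girth greater than $2k$ whose vertices can be merged in large groups while keeping the girth at least $2k$. The construction of Bodwin and Flics \cite{BF25} has these two levels. They start from the merged graph and split its vertices at random. We instead start from a dense graph of girth greater than $2k$ and choose the groups algebraically.

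\subsection{Clustered graphs}

A \emph{$k$-clustered graph} is a bipartite graph $H$, together with a partition of each of its two sides into \emph{clusters}, such that:
\begin{enumerate}
\item $H$ has girth greater than $2k$.
\item The \emph{quotient} multigraph, obtained by merging each cluster into one vertex and keeping all edges, has no cycle with fewer than $2k$ edges. Two parallel edges count as a cycle.
\end{enumerate}

\begin{lemma}\label{lem:cluster}
Let $H$ be a $k$-clustered graph with $\nu$ vertices and $N$ clusters, and let $0 < \eta \le 2$. There is a weighted graph with $\nu+N$ vertices, weighted girth at least $2k+\eta$, and lightness at least
$$\frac{|E(H)|}{N + \eta \nu/2}.$$
\end{lemma}

\begin{proof}
Give the edges of $H$ weight $1$. For each cluster add a new vertex, its \emph{center}, and join it to every vertex of the cluster by a \emph{spoke} of weight $\eta/2$. Then add bridges. The spokes and $N-1$ edges of weight $1$ form a spanning tree, which gives the lightness bound.

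The spokes form a forest. So every cycle $C$ contains $h \ge 1$ edges of $H$, and its heaviest edge has weight $1$. These $h$ edges form a closed trail in the quotient, which is bipartite. Hence $h$ is even and $h \ge 2k$. If $h \ge 2k+2$, then $w(C) \ge 2k+\eta$. If $h = 2k$, then $C$ is not a cycle of $H$, so it passes through a center and uses two spokes. Again $w(C) \ge 2k+\eta$.
\end{proof}

\subsection{Tight bounds for stretch below 5}

\begin{lemma}\label{lem:plane}
Let $q$ be a prime and let $1 \le m \le \sqrt{q}$ be an integer. There is a $2$-clustered graph with $2q^2$ vertices, $q^3$ edges, and at most $4q^2/m$ clusters.
\end{lemma}

\begin{proof}
Both sides are copies of $\F_q^2$. A left vertex $(x,y)$ is adjacent to a right vertex $(a,b)$ if $y+b = xa$. This is the usual point--line incidence graph, and it has $q^3$ edges. If distinct left vertices $(x,y)$ and $(x',y')$ have a common neighbor $(a,b)$, then $y-y' = (x-x')a$. This forces $x \ne x'$ and determines $(a,b)$. So the girth is greater than $4$.

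Partition $\F_q = \{0,\ldots,q-1\}$ into $\lceil q/m \rceil$ intervals, each of at most $m$ consecutive integers. The left clusters are the sets $\{x\} \times I$, where $I$ is an interval. The right clusters are the sets $\{a\} \times mI$, where $mI = \{mi : i \in I\} \subseteq \F_q$. There are $2q\lceil q/m \rceil \le 4q^2/m$ clusters.

Suppose that the edges $((x,y),(a,b))$ and $((x,y'),(a,b'))$ join the same two clusters. Then $y-y' \equiv i$ and $b-b' \equiv mj \pmod q$ for integers $i,j$ with $|i|,|j| < m$. Since $y+b = y'+b'$, the prime $q$ divides $i+mj$. But $|i+mj| \le m^2-1 < q$, so $i+mj=0$, and hence $i=j=0$. The two edges coincide. Thus the quotient is a simple bipartite graph, and has no cycle with fewer than $4$ edges.
\end{proof}

The next theorem includes the easy case $k=1$ for completeness.

\begin{theorem}\label{thm:tight}
For all $0 \le \eps < 2$,
$$\Lambda(n,1+\eps) = \Theta\left(\min\{n/\eps,\; n^2\}\right) \qquad\text{and}\qquad \Lambda(n,3+\eps) = \Theta\left(\min\{\sqrt{n}/\eps,\; n^{3/4}\}\right).$$
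The implied constants are absolute.
\end{theorem}

\begin{proof}
The upper bounds are given by Theorem \ref{thm:upper}. For the lower bounds we may assume that $n$ is large. We apply Lemma \ref{lem:cluster} with $\eta = 2/m$, where $m$ is a positive integer with $m\eps < 2$. The resulting weighted girth is then greater than $2k+\eps$.

For $k=1$, let $m$ be the largest such integer with $m \le n/4$, and put $s = m\lfloor n/(4m) \rfloor = \Omega(n)$. The graph $K_{s,s}$, with clusters of size $m$, is $1$-clustered. We obtain at most $4s \le n$ vertices and lightness at least $sm/4$.

For $k=2$, let $q$ be the largest prime with $4q^2 \le n$, so that $q = \Omega(\sqrt n)$. Let $m$ be the largest such integer with $m \le \sqrt{q}$, so that $m = \Omega(\min\{1/\eps, n^{1/4}\})$. From Lemma \ref{lem:plane} we obtain at most $4q^2 \le n$ vertices and lightness at least $q^3/(6q^2/m) = qm/6$.
\end{proof}

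\subsection{Stretch $5+\eps$}

For $k=3$ the quotient must also avoid $4$-cycles. We start from a standard source of graphs of girth $8$: the points of $\F_q^3$, and the lines whose directions come from a set in which any three are linearly independent (see, e.g., \cite{Wen91}). We will thicken each direction to a larger additive group, in such a way that any two of these groups meet only in $0$.

Let $r \ge 4$ be a power of $2$ and let $q = r^2$. For $x \in \F_q$ write $\bar x = x^r$. This map is a field automorphism of order two with fixed field $\F_r$. Define
$$\mathcal{U} = \{(u,y) \in \F_q^2 : y + \bar y = u \bar u\},$$
and for $a = (u,y) \in \mathcal{U}$ set
$$v_a = (1,u,y), \qquad j_a = (0,1,\bar u).$$
The vectors $v_a$ represent all points but one of the nondegenerate Hermitian curve $\bar X_0 X_2 + X_0 \bar X_2 = X_1 \bar X_1$.

\begin{fact}[\cite{Kes81,FHT86}]\label{fact:arc}
A nondegenerate Hermitian curve in the projective plane over $\F_{r^2}$ contains $r^2-r+1$ points, no three of which are collinear.
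\end{fact}

At least $r^2-r$ of these points lie in $\mathcal{U}$, and at most two of them share any value of $u$. Keep one point for each value that occurs. This gives a set $A \subseteq \mathcal{U}$ with distinct first coordinates and $q/4 \le |A| \le q$, such that any three of the vectors $v_a$, $a \in A$, are linearly independent.

Let $m$ be a power of $2$ with $m^2 \le r$. Choose distinct elements $c_1,\ldots,c_m \in \F_r$, and put $A_i = \{(u,y+c_i) : (u,y) \in A\}$. Since $c_i + \bar c_i = 0$, each $A_i$ lies in $\mathcal{U}$. The sets $A_i$ are disjoint. Each inherits the independence property of $A$, because the shift acts on the vectors $v_a$ as an invertible linear map.

Choose also additive subgroups $S_1,\ldots,S_m$ of $\F_r$, each of order $m$, any two of which meet only in $0$. For $m \ge 2$ these exist because $\F_r$ contains an additive copy of $\F_m^2$, in which we may take distinct lines through the origin. For $a \in A_i$ define the additive group
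$$B_a = \{x v_a + s j_a : x \in \F_q,\ s \in S_i\} \subseteq \F_q^3,$$
which has order $qm$.

\begin{lemma}\label{lem:spread}
If $a$ and $a'$ are distinct elements of $A_1 \cup \cdots \cup A_m$, then $B_a \cap B_{a'} = \{0\}$.
\end{lemma}

\begin{proof}
Write $a = (u,y) \in A_i$ and $a' = (u',y') \in A_{i'}$. Suppose that $x v_a + s j_a = x' v_{a'} + s' j_{a'}$, where $s \in S_i$ and $s' \in S_{i'}$. The first coordinate gives $x = x'$. In characteristic $2$, the other two coordinates give
\begin{equation}\label{eq:coords}
x(u+u') = s+s', \qquad x(y+y') = s \bar u + s' \bar u'.
\end{equation}

If $u = u'$, then $i \ne i'$ and $y \ne y'$. The first equation gives $s = s' \in S_i \cap S_{i'} = \{0\}$, and the second then gives $x=0$.

Now let $u \ne u'$. Eliminating $x$ from (\ref{eq:coords}) yields $sz = s'z'$, where
$$z = y+y'+(u+u')\bar u, \qquad z' = y+y'+(u+u')\bar u'.$$
By the equation defining $\mathcal{U}$, we have $z = \bar y + y' + u' \bar u$ and $z' = y + \bar y' + u \bar u'$. Thus $z' = \bar z$, and
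$$z + \bar z = (u+u')(\bar u + \bar u') \ne 0.$$
Since $s,s' \in \F_r$, adding the equation $sz = s' \bar z$ to its conjugate gives $s(z+\bar z) = s'(z+\bar z)$. So $s = s'$. Then $sz = s \bar z$ forces $s=0$, and (\ref{eq:coords}) gives $x=0$.
\end{proof}

\begin{lemma}\label{lem:space}
There is a $3$-clustered graph with at most $2mq^3$ vertices and at least $mq^4/4$ edges, in which every cluster has size $m$.
\end{lemma}

\begin{proof}
Let $H_i$ be the incidence graph between a copy of $\F_q^3$ and the affine lines with directions $v_a$, $a \in A_i$. Two lines share at most one point, so $H_i$ has no $4$-cycle. A $6$-cycle would be a triangle, whose sides have three distinct and linearly dependent directions. So $H_i$ has girth greater than $6$. Let $H$ be the disjoint union of $H_1,\ldots,H_m$. It has $m(q^3 + |A|q^2)$ vertices and $m|A|q^3$ edges.

The $m$ copies of a point of $\F_q^3$ form a cluster. For each $a$, the $m$ lines of direction $v_a$ that lie in one coset of $B_a$ form a cluster. In the quotient, a point and a coset are joined by exactly one edge if the coset contains the point, and by none otherwise. A $4$-cycle in the quotient would give two points $p \ne p'$ and two indices $a \ne a'$ with $p-p' \in B_a \cap B_{a'}$. This contradicts Lemma \ref{lem:spread}. Being bipartite, the quotient has no cycle with fewer than $6$ edges.
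\end{proof}

\begin{theorem}\label{thm:five}
For $n^{-1/13} \le \eps < 2$, we have $\Lambda(n,5+\eps) = \Omega(\eps^{-2/3} n^{1/3})$.
\end{theorem}

\begin{proof}
We may assume that $n$ is large. Let $m$ be the largest power of $2$ with $m\eps < 2$ and $4m^{13} \le n$, so that $m = \Omega(1/\eps)$. Let $r$ be the largest power of $2$ with $4mr^6 \le n$. Then $r \ge \max\{4,m^2\}$ and $q = r^2 = \Omega((n/m)^{1/3})$. Apply Lemma \ref{lem:cluster} with $\eta = 2/m$ to the graph of Lemma \ref{lem:space}. We obtain at most $4mq^3 \le n$ vertices, weighted girth greater than $6+\eps$, and lightness at least $mq/16 = \Omega(m^{2/3} n^{1/3})$.
\end{proof}

\section{Disproof of the weighted girth conjecture}\label{sec:conj}

Let $L_g(n)$ be the supremum of the lightness over weighted graphs with exactly $n$ vertices and weighted girth exactly $g$. Let $U_g(n)$ be the maximum of the lightness $|E|/(|V|-1)$ over connected unweighted graphs with \emph{at most} $n$ vertices and girth \emph{at least} $g$. These relaxations only favor the conjecture, which implies that $L_g(n) \le U_g(n)$. For fixed $g = 2k+1$, Fact \ref{fact:moore} gives
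\begin{equation}\label{eq:U}
U_g(n) \le \left(\tfrac12 + o(1)\right) n^{1/k} \qquad\text{and}\qquad U_g(n) \to \infty.
\end{equation}

Attaching to one vertex a $g$-cycle and some pendant edges, all of the same tiny weight, changes the lightness of a graph by an arbitrarily small amount. This gives the following.

\begin{observation}\label{ob:pad}
A graph with at most $n-g$ vertices and weighted girth at least $g$ has lightness at most $L_g(n)$.
\end{observation}

We first treat $g=3$ and $g=5$ by explicit constructions. The proof for a general $g = 2k+1$ then has two stages.
\begin{enumerate}
\item In Section \ref{sec:stage1} we turn an extremal unweighted graph into a nearly regular bipartite graph of girth at least $2k+2$. The number of vertices roughly doubles, which costs a factor of about $2^{1/k}$.
\item In Section \ref{sec:stage2} we spend the extra unit of girth on lowering the weights of a random spanning forest. This gains a factor of about $1+1/k$.
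\end{enumerate}

\subsection{Intuition: girth 3 and girth 5}\label{sec:int}

A star with spokes of weight $\frac12$ keeps its leaves at distance $1$ from each other, but costs only $\frac12$ per leaf. This is the familiar example of a Steiner tree that is half as heavy as a spanning tree, and it has no unweighted counterpart.

For $g=3$, take the complete multipartite graph with $m$ parts of size $m$ and unit weights. Give each part a center, joined to it by spokes of weight $\frac12$. Unit edges join different parts, so every cycle contains at least two of them. A cycle with exactly two also uses two spokes. Hence the weighted girth is at least $3$. The graph has $m^2+m$ vertices, weight at least $(m^4-m^3)/2$, and a spanning tree of weight at most $m^2/2+m$. By Observation \ref{ob:pad},
\begin{equation}\label{eq:three}
L_3(n) \ge (1-o(1))\, n.
\end{equation}

For $g=5$, apply Lemma \ref{lem:cluster} with $\eta=1$ to the graph of Lemma \ref{lem:plane} with $m = \lfloor \sqrt{q} \rfloor$. The result has $(2+o(1))q^2$ vertices, weighted girth at least $5$, and lightness at least $(1-o(1))q$. The ratio of consecutive primes tends to $1$, so
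\begin{equation}\label{eq:five}
L_5(n) \ge (1-o(1)) \sqrt{n/2}.
\end{equation}

For larger $g$ we have no explicit extremal graph to work with. Still, suppose we are given a graph of girth $2k+2$. We may lower the weights of a spanning tree to $1 - \frac{1}{2k+2}$, and the weighted girth remains at least $2k+1$. (Rescaling a spanning tree to trade stretch for lightness is an idea of Bartal, Filtser and Neiman \cite{BFN19}.) This gains a factor of $1+\frac{1}{2k+1}$, which is less than the cost $2^{1/k}$. We will show that if the discounted edges are chosen at random, then very few $(2k+2)$-cycles have more than half of their edges discounted. The discount can then be doubled, and that is enough.

\subsection{Stage I}\label{sec:stage1}

Fix $k \ge 2$, $g = 2k+1$ and $0 < \theta < 1$. The \emph{density} of a graph is its number of edges divided by its number of vertices.

\begin{lemma}\label{lem:regular}
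For every large $n$ there are a number $d \ge (1-o(1))\, U_g(n)$ and a bipartite graph $H$ of girth at least $2k+2$, with at most $2(1+\theta)n$ vertices, density at least $d/(1+\theta)$, and all degrees in $[d, 6d/\theta]$.
\end{lemma}

\begin{proof}
Take a graph attaining $U_g(n)$. By (\ref{eq:U}) its number of vertices tends to infinity, so its density is $(1-o(1))\, U_g(n)$. Its bipartite double cover has vertices $(v,0)$ and $(v,1)$ for each vertex $v$, with $(u,0)$ adjacent to $(v,1)$ whenever $u$ is adjacent to $v$. The cover has the same density and at most $2n$ vertices. A cycle of the cover has even length and projects to a non-backtracking closed walk, so its length is at least $2k+2$.

Let $H_0$ be a subgraph of the cover of maximum density, and let $d$ be that density. Every degree in $H_0$ is at least $d$, since deleting a vertex of smaller degree would raise the density.

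Put $D = \lceil 2d/\theta \rceil \le 3d/\theta$. Split each vertex $v$ of degree at least $2D$ into $\lfloor \deg(v)/D \rfloor$ vertices, dividing its edges so that each receives between $D$ and $2D$ of them. Let $H$ be the result. It is bipartite, and its cycles map to closed trails of $H_0$, so the girth has not decreased. The number of added vertices is at most $2|E(H_0)|/D \le \theta\, |V(H_0)|$. The lemma follows.
\end{proof}

The function $U_g$ might grow irregularly. The next lemma supplies values of $n$ at which the increase in the number of vertices costs little more than the Moore bound suggests.

\begin{lemma}\label{lem:growth}
Let $\beta = 2(1+2\theta)$. For infinitely many $n$, we have $U_g(\lceil \beta n \rceil) \le (1+\theta)\, \beta^{1/k}\, U_g(n)$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for all $n \ge n_0$, and define $n_{i+1} = \lceil \beta n_i \rceil$. Then $n_i = O(\beta^i)$, whereas $U_g(n_i) \ge (1+\theta)^i \beta^{i/k}$. This contradicts (\ref{eq:U}).
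\end{proof}

\subsection{Stage II}\label{sec:stage2}

Fix a constant $K \ge 1$. Let $H$ be a bipartite graph with $\nu$ vertices, girth at least $2k+2$, and all degrees in $[d,Kd]$. Each vertex independently picks one of its incident edges uniformly at random. An edge is \emph{marked} if at least one of its endpoints picks it. Let $c$ be the number of components of the spanning subgraph formed by the marked edges.

\begin{lemma}\label{lem:components}
$\mathbb{E}[c] \le 2\nu/\sqrt{d}$.
\end{lemma}

\begin{proof}
Draw an arc from each vertex along the edge it picks. All out-degrees are $1$, so each component contains exactly one directed cycle, possibly of length two. These cycles are disjoint, so at most $\nu/\sqrt{d}$ of them are longer than $\sqrt{d}$.

Fix a vertex $v$ and a length $\ell$, and reveal the arcs one by one, starting from $v$. For $v$ to lie on a directed cycle of length $\ell$, the first $\ell$ vertices visited must be distinct, and the last of them must pick the edge to $v$. This has probability at most $1/d$. Summing over $v$ and over $\ell \le \sqrt{d}$ bounds the expected number of remaining cycles by $\nu/\sqrt{d}$.
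\end{proof}

Call a cycle of $H$ \emph{bad} if it has length $2k+2$ and at least $k+2$ marked edges. Let $b$ be the number of bad cycles. The point of the next bound is that it does not depend on $d$.

\begin{lemma}\label{lem:bad}
$\mathbb{E}[b] \le (8K)^{k+2}\, \nu$.
\end{lemma}

\begin{proof}
Since the girth is greater than $2k$, two vertices are joined by at most one path with $k$ edges. A cycle of length $2k+2$ is therefore determined by any $k+2$ consecutive edges of it. So $H$ has at most $\nu (Kd)^{k+2}$ such cycles.

Consider $j$ distinct edges. If they are all marked, then each can be assigned an endpoint that picked it, and these endpoints are distinct. There are at most $2^j$ assignments, and each occurs with probability at most $d^{-j}$. A cycle of length $2k+2$ has at most $4^{k+2}$ subsets of edges. Hence
$$\mathbb{E}[b] \le \nu (Kd)^{k+2} \cdot 4^{k+2} \cdot (2/d)^{k+2} = (8K)^{k+2}\, \nu. \qedhere$$
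\end{proof}

\begin{lemma}\label{lem:gain}
There is a weighted graph on $V(H)$ with weighted girth at least $2k+1$ and lightness at least $(1+\frac1k - o(1)) \cdot |E(H)|/\nu$. Here $o(1)$ tends to $0$ as $d \to \infty$, with $k$ and $K$ fixed.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:components} and \ref{lem:bad} and Markov's inequality, some outcome satisfies both $c \le 6\nu/\sqrt{d}$ and $b \le 3(8K)^{k+2}\nu$. Fix this outcome, and let $F$ be a maximal forest of marked edges. From each bad cycle delete an edge that is not in $F$. Give the edges of $F$ weight $\frac{k}{k+1}$, give all other remaining edges weight $1$, and add bridges.

Every cycle $C$ of the resulting graph is a cycle of $H$ that is not bad. It contains an edge outside $F$, so its heaviest edge has weight $1$. If $C$ has $2k+2$ edges, then at most $k+1$ of them are in $F$, and
$$w(C) \ge 2k+2 - (k+1) \cdot \frac{1}{k+1} = 2k+1.$$
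Otherwise $C$ has at least $2k+4$ edges, because $H$ is bipartite. Then
$$w(C) \ge (2k+4) \cdot \frac{k}{k+1} = 2k+2 - \frac{2}{k+1} \ge 2k+1.$$

The forest $F$ extends to a spanning tree of weight at most $\frac{k}{k+1}\nu + c = (\frac{k}{k+1} + o(1))\, \nu$. Since $|E(H)| \ge d\nu/2$, the total weight of the graph is at least $|E(H)| - \nu - b = (1-o(1))\, |E(H)|$.
\end{proof}

\paragraph{Wrapping up.}
Let $n$ tend to infinity through the values given by Lemma \ref{lem:growth}, and put $n' = \lceil \beta n \rceil$. Apply Lemma \ref{lem:gain}, with $K = 6/\theta$, to the graph of Lemma \ref{lem:regular}. By (\ref{eq:U}) we have $d \to \infty$. For large $n$ the graph has at most $2(1+\theta)n \le n'-g$ vertices, so Observation \ref{ob:pad} gives
$$L_g(n') ~\ge~ \frac{1+\frac1k - o(1)}{1+\theta} \cdot U_g(n) ~\ge~ \frac{1+\frac1k - o(1)}{(1+\theta)^2\, \beta^{1/k}} \cdot U_g(n').$$
As $\theta \to 0$, the denominator tends to $2^{1/k}$. Also, $(1+\frac1k)^k > 2$ for $k \ge 2$. Together with (\ref{eq:U}), (\ref{eq:three}) and (\ref{eq:five}), this proves the following theorem.

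\begin{theorem}\label{thm:conj}
The weighted girth conjecture is false for every odd $g \ge 3$. Specifically,
$$\liminf_{n \to \infty} \frac{L_3(n)}{U_3(n)} \ge 2, \qquad \liminf_{n \to \infty} \frac{L_5(n)}{U_5(n)} \ge \sqrt{2},$$
and for every integer $k \ge 2$,
$$\limsup_{n \to \infty} \frac{L_{2k+1}(n)}{U_{2k+1}(n)} ~\ge~ \left(1+\frac1k\right) 2^{-1/k} ~>~ 1.$$
\end{theorem}

\section{Applications}\label{sec:apps}

A spanner of a metric may use an edge between any two points, but this freedom does not help in the worst case. Given a $t$-spanner of the shortest-path metric of $G$, replace each of its edges by a shortest path in $G$. The union of these paths is a $t$-spanner of $G$ of no greater weight. Moreover, $G$ and its metric have minimum spanning trees of the same weight. Since every finite metric embeds isometrically in $\ell_\infty$, we obtain the following. It contrasts with the constant lightness available in $\ell_p$ spaces of fixed dimension \cite{GS14}.

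\begin{corollary}
The bounds of Theorems \ref{thm:tight} and \ref{thm:five} hold for $n$-point metrics, and for $n$-point subsets of $\ell_\infty$. In particular, the optimal lightness of $3$-spanners in these settings is $\Theta(n^{3/4})$.
\end{corollary}

We turn to the comparison between lightness and sparsity. In the worst case, a $(2k-1)$-spanner needs $\gamma_k(n)/n$ edges per vertex \cite{ADDJS93}. Bodwin and Flics \cite{BF25} showed that the lightness is polynomially larger if the Erd\H{o}s girth conjecture holds with parameter $k-1$. This hypothesis is known for $k \in \{2,3,4,6\}$. Combining their random splitting with a growth argument like that of Lemma \ref{lem:growth} removes it for infinitely many $k$.

\begin{corollary}
For infinitely many $k$ there is $c>0$ such that $\Lambda(n,2k-1) \ge n^{c} \cdot \gamma_k(n)/n$ for infinitely many $n$.
\end{corollary}

\begin{proof}
Define $a_k$ by $1 + 1/a_k = \limsup_n \log \gamma_k(n)/\log n$. By Fact \ref{fact:moore}, $k \le a_k < \infty$. Fix $k \ge 2$ and write $a = a_{k-1}$. Every graph has a bipartite subgraph with at least half of its edges. So for infinitely many $N$ there is a bipartite graph $Q$ with $N$ vertices, girth at least $2k$, and $e = N^{1+1/a+o(1)}$ edges. Two vertices of $Q$ are joined by at most one path with $k-1$ edges. Hence a $2k$-cycle is determined by two opposite oriented edges, and $Q$ has at most $4e^2$ such cycles.

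Replace each vertex of $Q$ by a cluster of $m = \lceil (8e)^{1/(2k)} \rceil$ vertices. Attach each end of each edge to an independent, uniformly random vertex of its cluster. A cycle of length at most $2k$ in the new graph must come from a $2k$-cycle of $Q$, and each of those survives with probability $m^{-2k} \le 1/(8e)$. In some outcome at most $e/2$ survive. Deleting an edge from each leaves a $k$-clustered graph with at least $e/2$ edges.

Put $n = (m+1)N$. Lemma \ref{lem:cluster} with $\eta = 2/m$ gives
$$\Lambda(n,2k-1) ~\ge~ \frac{e}{4N} ~=~ n^{1/b_k - o(1)}, \qquad\text{where}\quad b_k = a_{k-1} + \frac{a_{k-1}+1}{2k}.$$
The claim therefore holds for every $k$ with $b_k < a_k$. If there were only finitely many such $k$, then $a_k + 1 \le (1+\frac{1}{2k})(a_{k-1}+1)$ for all large $k$. This would give $a_k = O(\sqrt{k})$, contradicting $a_k \ge k$.
\end{proof}

\begin{thebibliography}{ADDJS93}
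\small

\bibitem[ADDJS93]{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 9, 1993.

\bibitem[AHL02]{AHL02} N.~Alon, S.~Hoory, and N.~Linial. The Moore bound for irregular graphs. \emph{Graphs Combin.}, 18, 2002.

\bibitem[BF25]{BF25} G.~Bodwin and J.~Flics. A lower bound for light spanners in general graphs. In \emph{Proc. SODA}, 2025. arXiv:2406.04459.

\bibitem[BFN19]{BFN19} Y.~Bartal, A.~Filtser, and O.~Neiman. On notions of distortion and an almost minimum spanning tree with constant average distortion. \emph{J. Comput. Syst. Sci.}, 105, 2019.

\bibitem[BLW17]{BLW17} G.~Borradaile, H.~Le, and C.~Wulff-Nilsen. Minor-free graphs have light spanners. In \emph{Proc. FOCS}, 2017.

\bibitem[BLW19]{BLW19} G.~Borradaile, H.~Le, and C.~Wulff-Nilsen. Greedy spanners are optimal in doubling metrics. In \emph{Proc. SODA}, 2019.

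\bibitem[Bod25]{Bod25} G.~Bodwin. An alternate proof of near-optimal light spanners. \emph{TheoretiCS}, Article 2, 2025. arXiv:2305.18647.

\bibitem[CDNS95]{CDNS95} B.~Chandra, G.~Das, G.~Narasimhan, and J.~Soares. New sparseness results on graph spanners. \emph{Int. J. Comput. Geom. Appl.}, 5, 1995.

\bibitem[CW18]{CW18} S.~Chechik and C.~Wulff-Nilsen. Near-optimal light spanners. \emph{ACM Trans. Algorithms}, 14, 2018.

\bibitem[DHN93]{DHN93} G.~Das, P.~Heffernan, and G.~Narasimhan. Optimally sparse spanners in 3-dimensional Euclidean space. In \emph{Proc. SoCG}, 1993.

\bibitem[ENS15]{ENS15} M.~Elkin, O.~Neiman, and S.~Solomon. Light spanners. \emph{SIAM J. Discrete Math.}, 29, 2015. arXiv:1404.7703.

\bibitem[Erd59]{Erd59} P.~Erd\H{o}s. Graph theory and probability. \emph{Canad. J. Math.}, 11, 1959.

\bibitem[FHT86]{FHT86} J.~C. Fisher, J.~W.~P. Hirschfeld, and J.~A. Thas. Complete arcs in planes of square order. \emph{Ann. Discrete Math.}, 30, 1986.

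\bibitem[FS20]{FS20} A.~Filtser and S.~Solomon. The greedy spanner is existentially optimal. \emph{SIAM J. Comput.}, 49, 2020.

\bibitem[Got15]{Got15} L.-A. Gottlieb. A light metric spanner. In \emph{Proc. FOCS}, 2015.

\bibitem[GS14]{GS14} L.-A. Gottlieb and S.~Solomon. Light spanners for snowflake metrics. In \emph{Proc. SoCG}, 2014.

\bibitem[Kes81]{Kes81} B.~C. Kestenband. Unital intersections in finite projective planes. \emph{Geom. Dedicata}, 11, 1981.

\bibitem[LS23]{LS23} H.~Le and S.~Solomon. A unified framework for light spanners. In \emph{Proc. STOC}, 2023.

\bibitem[Wen91]{Wen91} R.~Wenger. Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s. \emph{J. Combin. Theory Ser. B}, 52, 1991.

\end{thebibliography}

\end{document}
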